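\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\bf Serre's problem on soluble conics \\ for arbitrary linear systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every linear system of plane conics over $\Q$ we find the order of magnitude of the
number of members of bounded height that have a rational point.
It agrees with Serre's upper bound.
\end{abstract}

\paragraph{Notations.}

Throughout, $B$ is a large real number, $\mathcal L=\log B$, and $p$ is a prime.
For a vector $x$ we write $|x|$ for the largest absolute value of its coordinates.
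If they are integers, $\gcd(x)$ is their greatest common divisor, and $p\mid x$ means
$p\mid\gcd(x)$. The symbols $(a,b)$, $[a,b]$, $\mu$, $\tau$, $\Omega$, $v_p$ have their
customary arithmetic meaning, and $e(t)=\exp(2\pi i t)$.
An estimate containing $\eps$ is claimed for every fixed $\eps>0$.
Implied constants may depend on $\eps$, on the linear system, and on the auxiliary objects
chosen once and for all for that system.
A conic is \emph{soluble} over a field if it has a point over it; when no field is named we
mean $\Q$.

\section{Introduction and statement of the result.}

Let $Q_1,\dots,Q_s$, where $2\le s\le 6$, be linearly independent quadratic forms in
$y=(y_0,y_1,y_2)$ with integer coefficients. They span the linear system of conics
\[
  Q_x(y)=x_1Q_1(y)+\dots+x_sQ_s(y)=0 .
\]
The determinant $\Delta(x)$ of the Hessian matrix of $Q_x$ is a cubic form, and we assume that
it does not vanish identically. Put
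\[
  N(B)=\#\{x\in\Z^s:\ |x|\le B,\ \gcd(x)=1,\ \Delta(x)\ne0,\ Q_x=0 \text{ is soluble}\}.
\]
The generic member of the system defines an element of the Brauer group of the function field
of $\PP^{s-1}$. Let $\rho$ be the number of $\Q$-irreducible hypersurfaces along which this
element has a non-trivial residue. All of them lie in $\Delta=0$. A simple factor of $\Delta$ is
counted exactly when the two lines that form the generic singular conic above it are not defined
over its function field.

In 1990 Serre \cite{Serre} proved with the large sieve that
\begin{equation}\label{serre}
  N(B)\ll B^s\mathcal L^{-\rho/2}.
\end{equation}
He obtained such a bound for every family of conics over a projective space and asked whether
it gives the true order. The expected positive answer is now a case of a conjecture of Loughran
and Smeets \cite{LS}.

The answer is known for the two classical linear systems. For the diagonal conics
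($s=3$, $\rho=3$) the lower bound is due to Hooley \cite{Hooley1} and Guo \cite{Guo}, and an
asymptotic formula to Loughran, Rome and Sofos \cite{LRS}. For the system of all conics
($s=6$, $\rho=1$) the lower bound is due to Hooley \cite{Hooley2}, and an asymptotic formula to
Gamburd, Ghosh, Sarnak and Whang \cite{GGSW}.

Sofos \cite[Theorem 1.1]{Sofos} showed that Serre's bound is sharp for every non-singular conic
bundle over $\PP^1_\Q$ that has a smooth soluble fibre and whose non-split fibres lie over closed
points of total degree at most $3$. This covers all pencils, that is, the case $s=2$.
Further results treat toric bases \cite{Loughran}, families over $\PP^1$ whose non-split fibres
lie over rational points \cite{LM}, and families with enough parameters for the circle method
\cite{DLS}; see also \cite{CKR,Sofos2}. To our knowledge the question has remained open for a
general linear system with $s=3$, $4$ or $5$.

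We answer it for all linear systems.

\begin{theorem}\label{T1}
For every linear system of conics as above we have
\begin{equation}\label{main}
  B^s\mathcal L^{-\rho/2}\ll N(B)\ll B^s\mathcal L^{-\rho/2}.
\end{equation}
If $s\ge3$ and $Q_1,\dots,Q_s$ have no common zero in $\PP^2(\C)$, then $\rho$ is the number of
irreducible factors of $\Delta$ over $\Q$.
\end{theorem}

For example, the net
\[
  x_1(y_0^2+y_1y_2)+x_2(y_1^2+y_0y_2)+x_3(y_2^2+y_0y_1)=0
\]
degenerates along the smooth cubic $x_1^3+x_2^3+x_3^3=5x_1x_2x_3$, and here $N(B)$ has order
$B^3\mathcal L^{-1/2}$. The proof also shows that the lower bound persists when $x$ is confined,
at finitely many places, to neighbourhoods in $\PP^{s-1}$ of a given smooth soluble member.

We detect solubility by a sum of quadratic symbols over the divisors $d$ of $\Delta(x)$, halve
the range of $d$ by reciprocity, and remove the resulting divisor weight with a sieve.
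This plan follows Sofos \cite{Sofos}, with precedents in \cite{Guo,Hooley1,FI}.
The difficulty is that $d$ runs up to $B^{3/2}$. For a net, Poisson summation and the sharp bound
for the complete sums leave an error $O(d^{1+\eps})$ for each $d$. These errors add up to the size
of the main term, whereas the sieve needs a saving of a power of $B$.

To obtain it we identify the complete sums. A frequency $h$ defines a pencil inside the net, and
the complete sums are the coefficients of the Artin $L$-function attached to the four base points
of this pencil. We find cancellation in them, on average over $h$, by Linnik's device of raising a
sum to a high power before applying a large sieve inequality. Duke and Kowalski \cite{DK} used
this device in a similar way for automorphic $L$-functions.

We do not obtain the asymptotic formula predicted in \cite{LRS}, and we make no claim about
families whose coefficients are not linear.

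\section{Some lemmas.}

The first two lemmas are known. We start with the quantitative form of Hilbert's irreducibility
theorem, due to Cohen \cite{Cohen}; see also \cite[\S9.2 and \S13.1]{SerreMW}.

\begin{lemma}\label{L1}
Let $Y\to Y_0$ be a finite surjective morphism of degree $n$ between absolutely irreducible
varieties over $\Q$, where $Y_0$ is open in $\A^j$, and let $H\ge1$. With $O(H^{j-1/2+\eps})$
exceptions, every $h\in\Z^j$ with $|h|\le H$ lies in $Y_0$, and its fibre consists of $n$
distinct points that are conjugate over $\Q$.
\end{lemma}

The second is the lower bound in the fundamental lemma of the sieve \cite[Lemma 6.3]{IK}.

\begin{lemma}\label{L2}
For every $C>0$ there is $u\ge1$ with the following property. Let $Z\ge2$, $X\ge0$, let $P$ be a
product of distinct primes below $Z$, and let $g$ be multiplicative with
$0\le g(p)\le\min(1/2,C/p)$ for $p\mid P$. Suppose that a weight $a(x)\ge0$ and an integer $m(x)$
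are attached to each element $x$ of a finite set. Then
\[
  \sum_{(m(x),P)=1}a(x)\ \ge\ \frac X2\prod_{p\mid P}(1-g(p))
  -\sum_{\substack{q\mid P\\ q\le Z^u}}\Big|\sum_{q\mid m(x)}a(x)-Xg(q)\Big| .
\]
\end{lemma}

Next we sort the linear systems according to their base points.

\begin{lemma}\label{L3}
Let $s\ge3$. If the system has no base point in $\PP^2(\C)$, then
\begin{itemize}
\item[\rm(I)] the form $F=\Delta$ has no repeated factor, and it has exactly $\rho$ irreducible
factors over $\Q$.
\end{itemize}
If it has a base point, then either all its smooth members are soluble, or
\begin{itemize}
\item[\rm(II)] $s\le4$, $\rho=1$, and there are a non-square integer $a$ and a non-singular
integral quadratic form $F$ in $s$ variables such that, whenever $\Delta(x)\ne0$, the conic
$Q_x=0$ is isomorphic over $\Q$ to $y_1^2-ay_2^2=F(x)y_0^2$.
\end{itemize}
\end{lemma}

{\bf Proof:} Suppose that there is no base point. If $Q_x$ has rank $2$ and singular point $v$,
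then the adjugate of its matrix is a non-zero multiple of $vv^T$. Hence $\nabla\Delta(x)$ is a
non-zero multiple of $(Q_1(v),\dots,Q_s(v))\ne0$. A repeated factor of $\Delta$ would be linear,
and would therefore give a vector space of dimension $s-1\ge2$ consisting of forms of rank at most
$1$. No such space exists, because the sum of the squares of two independent linear forms has
rank $2$.

It remains to see that every factor of $\Delta$ is counted in $\rho$. We work over $\C$.
The variety $Y\subset\PP^{s-1}\times\PP^2$ given by $Q_x(y)=0$ is a $\PP^{s-2}$-bundle over
$\PP^2$. So it is smooth, and its Picard group is generated by the two hyperplane classes.
In particular the two lines $l_1,l_2$ of a conic of rank $2$ are numerically equivalent on $Y$.
Suppose that these lines were defined over the function field of a component of $\Delta=0$.
The pull-back of this component to $Y$ would then be a sum of two divisors $E_1+E_2$, where over a
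general point $E_i$ contains $l_i$ but not the other line. As the two lines meet, we have
$E_1\cdot l_2>0$ and $E_2\cdot l_1>0$. But $(E_1+E_2)\cdot l_1=0$, so
$E_1\cdot l_1<0<E_1\cdot l_2$, which is a contradiction. This proves (I).

Now suppose that there are base points. On a smooth member the system cuts out a space of binary
quartics of dimension $s-1\ge2$, so there are at most three of them. If one has odd degree over
$\Q$, then every smooth member is soluble, by Springer's theorem. Otherwise there are two
conjugate base points. After a rational change of $y$ they are given by $y_0=y_1^2-ay_2^2=0$, and
\[
  Q_x=L_0(y_1^2-ay_2^2)+y_0(2L_1y_1-2aL_2y_2+L_3y_0),
\]
where $x\mapsto(L_0,\dots,L_3)$ is an injective linear map over $\Q$. Thus $s\le4$.
If $\Delta(x)\ne0$ then $L_0\ne0$, and
\[
  L_0Q_x=(L_0y_1+L_1y_0)^2-a(L_0y_2+L_2y_0)^2-Fy_0^2,\qquad F=L_1^2-aL_2^2-L_0L_3 .
\]
If $F(x)$ is singular, then $s=3$ and the image of the map is the orthogonal complement of an
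isotropic vector of the quaternary form $L_1^2-aL_2^2-L_0L_3$. By Witt's theorem
$F=M_1^2-aM_2^2$ with rational linear forms $M_i$, and again all smooth members are soluble.
If $F(x)$ is non-singular, then it is absolutely irreducible, so $a$ is not a square in the
function field of $F=0$, and $\rho=1$. Multiplying $F$ by a square we obtain (II). $\square$

\medskip

For the rest of this section we are in case (I) or (II). In both cases $F$ has $\rho$ irreducible
factors over $\Q$, none repeated. Let $C_x$ be the conic $Q_x=0$ in case (I), and the conic
$y_1^2-ay_2^2=F(x)y_0^2$ in case (II). In case (II) we write $\chi$ for the non-principal
character $\big(\frac{4a}{\cdot}\big)$.

In case (I) three general members of the system have no common point. A unimodular change of $x$
does not affect \eqref{main}, so we may assume that $Q_1,Q_2,Q_3$ have no common zero. Then
\[
  \Phi=(Q_1:Q_2:Q_3):\ \PP^2\longrightarrow\PP^2
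\]
is a finite morphism of degree $4$.

We fix a constant $p_0\ge100$, sufficiently large in terms of the system, and denote by
$\mathcal N$ the set of positive integers with no prime factor up to $p_0$. For $p>p_0$ the
following then holds. In case (I) the $Q_i$ are linearly independent modulo $p$, and
$Q_1,Q_2,Q_3$ have no common zero over $\overline{\F}_p$; by B\'ezout's theorem each fibre of
$\Phi$ modulo $p$ has at most $4$ points. In case (II) we have $p\nmid a$, and $F$ is non-singular
modulo $p$. In both cases $F$ has $O(p^{s-1})$ zeros in $\F_p^s$, and $O(p^{s-2})$ of them are
zeros of $\nabla F$.

For $p>p_0$ define $\psi_p(x)$ by
\begin{equation}\label{psi}
  \#C_x(\F_p)=p+1+p\,\psi_p(x),
\end{equation}
with one exception: in case (I) with $s=3$ we put $\psi_p(x)=0$ when $p\mid x$.
If $C_x$ has rank $2$ modulo $p$, then $\psi_p(x)$ is $1$ or $-1$ according as its two lines are
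rational or not. If the rank is $1$ or $3$, then $\psi_p(x)=0$. In case (I) with $s\ge4$ and
$p\mid x$ we have $\psi_p(x)=p$. Note that $\psi_p(\lambda x)=\psi_p(x)$ for $p\nmid\lambda$.

For square-free $f\in\mathcal N$ put
\[
  \psi_f(x)=\prod_{p\mid f}\psi_p(x),\qquad
  \beta_f(h)=f^{2-s}\sum_{x\bmod f}\psi_f(x)\,e\Big(\frac{h\cdot x}{f}\Big).
\]
The Chinese remainder theorem and the invariance just noted give
$\beta_f(h)=\prod_{p\mid f}\beta_p(h)$. In case (I), for $p\nmid h$, let $\nu_p(h)$ be the number
of $y\in\PP^2(\F_p)$ for which $(Q_1(y),\dots,Q_s(y))$ is proportional to $h$.

\begin{lemma}\label{L4}
For $p>p_0$ the values of $\beta_p(h)$ are as follows:
\[
\begin{array}{l|cc}
 & p\mid h & p\nmid h\\ \hline
\text{\rm case (I), } s=3 & 0 & \nu_p(h)-1\\
\text{\rm case (I), } s\ge4 & 1 & \nu_p(h)\\
\text{\rm case (II)} & \chi(p)\,p+O(1) & O(1)
\end{array}
\]
\end{lemma}

{\bf Proof:} Consider case (I), and use \eqref{psi} for all $x$ at first. For a given
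$y\in\PP^2(\F_p)$ the $x$ with $Q_x(y)=0$ form a hyperplane. The sum of $e(h\cdot x/p)$ over it is
$p^{s-1}$ if $h$ is a multiple of $(Q_1(y),\dots,Q_s(y))$, and is $0$ otherwise. Hence
$p^{s-1}\beta_p(h)$ equals $p^{s-1}\nu_p(h)$ if $p\nmid h$, and equals
$(p^2+p+1)p^{s-1}-(p+1)p^s=p^{s-1}$ if $p\mid h$. For $s=3$, changing $\psi_p(0)$ from $p$ to $0$
subtracts $1$ from every $\beta_p(h)$.

In case (II) we have $\psi_p(x)=\chi(p)$ if $p\mid F(x)$, and $\psi_p(x)=0$ otherwise.
A non-singular quadratic form in three or four variables has $p^{s-1}+O(p^{s-2})$ zeros, which
gives the first entry. If $p\nmid h$, we sum along the lines through the origin and get
$p^{s-2}\beta_p(h)=\chi(p)(1+pN_1-N_0)$. Here $N_0\ll p^{s-2}$ counts the points of the projective
quadric $F=0$, and $N_1\ll p^{s-3}$ counts those with $h\cdot x=0$. $\square$

\medskip

Let $1\le H\le D$, and let $c_f$ be complex numbers with $|c_f|\le1$, supported on the square-free
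$f\in\mathcal N$ with $D<f\le2D$. The next two lemmas estimate
\begin{equation}\label{U}
  U=\sum_{0<|h|\le H}\Big|\sum_f c_f\,\beta_f(h)\Big| .
\end{equation}
The first of them is the main step of the proof. It improves the trivial bound $H^3D^{1+\eps}$.

\begin{lemma}\label{L5}
In case {\rm(I)} with $s=3$ there is $\delta\in(0,1/4]$, depending only on the system, such that
\[
  U\ll H^{3-\delta}D^{1+\eps}.
\]
\end{lemma}

{\bf Proof:} There is a non-zero form $R\in\Z[h_1,h_2,h_3]$ of positive degree such that $\Phi$ is
finite and \'etale of degree $4$ over the open subscheme $R\ne0$ of $\PP^2_\Z$.
Let $h\in\Z^3$ and $R(h)\ne0$. The absolute Galois group of $\Q$ permutes the four points of
$\Phi^{-1}(h)$. We write this permutation representation as $1\oplus\mathcal V_h$. It is
unramified at every $p\nmid R(h)$. If also $p>p_0$, then a Frobenius element at $p$ has
$\nu_p(h)$ fixed points, so by Lemma~\ref{L4}
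\begin{equation}\label{trace}
  \beta_p(h)=\operatorname{tr}(\mathrm{Frob}_p\mid\mathcal V_h).
\end{equation}
For all $h$ we extend $\beta_n(h)$ to a completely multiplicative function of $n\in\mathcal N$.
It is real, and $|\beta_n(h)|\le3^{\Omega(n)}$. For $M\ge1$ and $|h|,|h'|\le H$ put
\[
  \Sigma(h,h')=\sum_{n\in\mathcal N}\beta_n(h)\beta_n(h')\exp(-n/M).
\]
Since $p_0\ge100$, for every pair we have
\begin{equation}\label{triv}
  \Sigma(h,h')\ll M^{1+\eps}\sum_{n\in\mathcal N}9^{\Omega(n)}n^{-1-\eps}\ll M^{1+\eps}.
\end{equation}

Call the pair $(h,h')$ \emph{independent} if $R(h)R(h')\ne0$ and the $16$ points of
$\Phi^{-1}(h)\times\Phi^{-1}(h')$ are conjugate over $\Q$. Consider the variety of all
$(y,y',h,h')\in\PP^2\times\PP^2\times\A^6$ with $R(h)R(h')\ne0$, $y\in\Phi^{-1}(h)$ and
$y'\in\Phi^{-1}(h')$. It is a $\mathbb G_m^2$-bundle over an open subset of $\PP^2\times\PP^2$,
so it is absolutely irreducible. By Lemma~\ref{L1}, all but $O(H^{11/2+\eps})$ of our pairs are
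independent.

Fix an independent pair. The invariants of $(1\oplus\mathcal V_h)\otimes(1\oplus\mathcal V_{h'})$
have dimension one, so $\mathcal V=\mathcal V_h\otimes\mathcal V_{h'}$ has no non-zero invariant
vector. The standard three-dimensional representation of $S_4$ is the symmetry group of the
tetrahedron with vertices $(\pm1,\pm1,\pm1)$, the product of the signs being $1$. Thus it consists
of signed permutation matrices, and the same is true of $\mathcal V$. We split the nine coordinate
axes of $\mathcal V$ into Galois orbits. This shows that $\mathcal V$ is a direct sum of
representations induced from characters of order at most $2$ of number fields. None of these
characters is trivial, because $\mathcal V$ has no invariants. Hence the Artin $L$-function
$L(z,\mathcal V)$ is a product of Hecke $L$-functions of non-trivial quadratic characters, and it
is entire.

The order of the image of $\mathcal V$ divides $24^2$. So $\mathcal V$ is tamely ramified at all
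$p\ge5$, and the exponents of $2$ and $3$ in its conductor $\mathfrak q$ are absolutely bounded.
Therefore $\mathfrak q\ll|R(h)R(h')|^9$. The functional equation and the Phragm\'en--Lindel\"of
principle (see \cite[Ch.~5]{IK}) give
\[
  L(z,\mathcal V)\ll\mathfrak q\,(1+|z|)^9\qquad(3/4\le\operatorname{Re}z\le2).
\]
For $\operatorname{Re}z>1$ write
\[
  \sum_{n\in\mathcal N}\frac{\beta_n(h)\beta_n(h')}{n^z}
  =\prod_{p>p_0}\Big(1-\frac{\beta_p(h)\beta_p(h')}{p^z}\Big)^{-1}=L(z,\mathcal V)\,E(z).
\]
Let $\operatorname{Re}z\ge3/4$. We have $9p^{-3/4}<1/2$ for $p>p_0$, so every Euler factor of $E$
is holomorphic and $O(1)$. By \eqref{trace} the factors with $p>p_0$ and $p\nmid R(h)R(h')$ are
$1+O(p^{-3/2})$. Thus $E$ is holomorphic in this half-plane and $E(z)\ll H^\eps$. Moving the line
of integration in Mellin's formula, we obtain
\begin{equation}\label{indep}
  \Sigma(h,h')=\frac1{2\pi i}\int_{(3/4)}\Gamma(z)L(z,\mathcal V)E(z)M^z\,dz\ll H^{C}M^{3/4},
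\end{equation}
with a positive integer $C$ depending only on $R$.

Now put $J=4(C+1)$, $M=(2D)^J$ and $S(h)=\sum_f c_f\beta_f(h)$. By complete multiplicativity
\[
  S(h)^J=\sum_{n\in\mathcal N,\ n\le M}b_n\beta_n(h),
\]
where the $b_n$ do not depend on $h$ and $b_n\ll M^\eps$. Choose $\xi_h$ of modulus $1$ with
$|S(h)|^J=\xi_hS(h)^J$. We apply Cauchy's inequality in $n$, insert the weight $\exp(-n/M)$, and
use \eqref{triv} and \eqref{indep}. With $h,h'$ running over the range in \eqref{U}, this gives
\begin{align*}
  \Big(\sum_h|S(h)|^J\Big)^2
  &\ll M^{1+\eps}\sum_{n\in\mathcal N}\exp(-n/M)\Big|\sum_h\xi_h\beta_n(h)\Big|^2
   \le M^{1+\eps}\sum_{h,h'}|\Sigma(h,h')|\\
  &\ll M^{2+\eps}\big(H^{11/2}+H^{6+C}M^{-1/4}\big)\ll M^{2+\eps}H^{11/2},
\end{align*}
since $M^{1/4}\ge H^{C+1}$. Finally, by H\"older's inequality,
\[
  U\ll H^{3-3/J}\big(H^{11/4}M^{1+\eps}\big)^{1/J}\ll H^{3-1/(4J)}D^{1+\eps}.
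\]
So we may take $\delta=1/(4J)$. $\square$

\medskip

In the other cases no cancellation in $f$ is needed, and there we put $\delta=1/4$.

\begin{lemma}\label{L6}
We have $U\ll D^\eps(H^4+DH^{3-\delta})$ in case {\rm(I)}, and $U\ll D^{1+\eps}H^4$ in case
{\rm(II)}.
\end{lemma}

{\bf Proof:} In case (II) Lemma~\ref{L4} gives $\beta_f(h)\ll f^\eps\,(f,\gcd(h))$. The claim
follows, since $s\le4$ and $\sum_{f\le2D}(f,n)\le2D\tau(n)$.

In case (I) we may suppose that $s\ge4$, by Lemma~\ref{L5}. The morphism $(Q_1:\dots:Q_4)$ maps
$\PP^2$ onto an absolutely irreducible surface $G=0$ in $\PP^3$, where $G$ is a form with integer
coefficients. We have $\deg G\ge2$, because the $Q_i$ are linearly independent.
Write $h=(h',h'')$ with $h'\in\Z^4$. By Lemma~\ref{L4} we have $\beta_p(h)\ge0$. The sum of
$\beta_p(h',h'')$ over $h''$ modulo $p$ equals $1$ if $p\mid h'$. Otherwise it is the number of
$y\in\PP^2(\F_p)$ that are mapped to $h'$, and these lie in one fibre of $\Phi$. So this sum is at
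most $4$, and it vanishes unless $p\mid G(h')$. As $H<f$, it follows that
\[
  U\ll D^\eps\,\#\{(h',f):\ |h'|\le H,\ f\le2D,\ f\mid G(h')\}.
\]
There are $O(H^{4+\eps})$ such pairs with $G(h')\ne0$. To count the zeros of $G$, project the cone
$G=0$ onto $\A^3$ along a primitive integer vector at which $G$ does not vanish. This is a finite
morphism of degree $\deg G\ge2$. By Lemma~\ref{L1} there are $O(H^{5/2+\eps})$ integer zeros with
$|h'|\le H$. Hence $U\ll D^\eps(H^4+DH^{5/2})$. $\square$

\medskip

The last lemma controls the square factors of $F(x)$. The second part of its proof is the argument
of Ekedahl's sieve \cite{Ekedahl}.

\begin{lemma}\label{L7}
Let $1\le L\le B^{1/5}$, and let $\mathcal E$ be the set of $x\in\Z^s$ with $|x|\le B$ that satisfy
at least one of the following conditions:
\begin{itemize}
\item[\rm(a)] $\ell^2\mid F(x)$ for some square-free $\ell\in\mathcal N$ with $L<\ell\le B^{4/5}$;
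\item[\rm(b)] $p\mid F(x)$ and $p\mid\nabla F(x)$ for some $p>B^{4/5}$.
\end{itemize}
Then $\#\mathcal E\ll B^{s+\eps}L^{-1}$.
\end{lemma}

{\bf Proof:} Fix $\ell$ as in (a) and $t\mid\ell$. There are $O(\ell^{s-1+\eps}/t)$ classes $\xi$
modulo $\ell$ with $\ell\mid F(\xi)$ and $(\ell,\gcd(\nabla F(\xi)))=t$. For $x=\xi+\ell v$ we have
$F(x)\equiv F(\xi)+\ell\,\nabla F(\xi)\cdot v\pmod{\ell^2}$. So the condition $\ell^2\mid F(x)$
confines $v$ to a coset of a sublattice of $\Z^s$ of index $\ell/t$. The successive minima of this
lattice are at least $1$. By Minkowski's second theorem the coset contains
$O\big((B/\ell)^s\,t/\ell+(B/\ell)^{s-1}\big)$ points with $|v|\ll B/\ell$. Summing over $t$ and
$\ell$, we find that (a) holds for
\[
  \ll B^\eps\sum_{L<\ell\le B^{4/5}}\big(B^s\ell^{-2}+B^{s-1}\big)\ll B^{s+\eps}L^{-1}
\]
vectors $x$.

For (b) we make a unimodular change of variables after which $F(1,0,\dots,0)\ne0$. Since $F$ has
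no repeated factor, its discriminant with respect to $x_1$ is a non-zero form
$\mathfrak D(x_2,\dots,x_s)$. There are $O(B^{s-1})$ vectors $x$ with $\mathfrak D=0$.
If $x_2,\dots,x_s$ are given and $\mathfrak D\ne0$, then the prime $p$ in (b) divides
$\mathfrak D$. This leaves $O(1)$ choices for $p$, and for each of them $O(B^{1/5})$ choices for
$x_1$. So (b) holds for $O(B^{s-4/5})$ vectors. $\square$

\section{Proof of Theorem~\ref{T1}.}

\paragraph{Beginning.}

In view of \eqref{serre} and Lemma~\ref{L3}, only the lower bound in \eqref{main} remains to be
proved.

The system has a smooth soluble member. To see this, take linearly independent $x',x''\in\Z^s$
with $\Delta(x')\ne0$, and put $x(y)=Q_{x''}(y)\,x'-Q_{x'}(y)\,x''$. The conic with parameter
$x(y)$ passes through $y$. The polynomial $\Delta(x(y))$ is non-zero at any complex $y$ with
$Q_{x'}(y)=0\ne Q_{x''}(y)$, so it is non-zero at some rational $y$. We fix a primitive $x^*\in\Z^s$
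for which $\Delta(x^*)\ne0$ and $Q_{x^*}=0$ is soluble.

If $s=2$, we apply the theorem of Sofos quoted in Section~1 to a non-singular conic bundle model of
the pencil. Its non-split fibres lie over zeros of $\Delta$, and \eqref{main} follows. If all
smooth members are soluble, then $N(B)\gg B^s$. So we may assume that case (I) or (II) holds.

On the set $F\ne0$, the solubility of $C_x$ over $\Q_p$ and the number $v_p(F(x))$ are locally
constant, and they do not change when $x$ is multiplied by a $p$-adic unit. Hence there is an
integer $W$, whose prime factors are exactly the primes up to $p_0$, with the following property.
If
\begin{equation}\label{cong}
  x\equiv\lambda x^*\pmod W\quad\text{for some $\lambda$ with }(\lambda,W)=1,
\end{equation}
then for all $p\le p_0$ the conic $C_x$ is soluble over $\Q_p$, $p\nmid x$, and
$v_p(F(x))=v_p(F(x^*))$. Let $\theta(x)$ be the characteristic function of \eqref{cong}.

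Next fix a non-zero smooth function $w:\R^s\to[0,1]$, supported in a small closed ball around
$x^*/(2|x^*|)$. We take the ball so small that on it $|x|\le1$, $\Delta(x)F(x)\ne0$, and $C_x$ is
soluble over $\R$. Let $\mathcal X$ be the set of $x\in\Z^s$ with $\theta(x)w(x/B)\ne0$.
For $x\in\mathcal X$ put
\[
  m=m(x)=|F(x)|/F_0,\qquad F_0=\prod_{p\le p_0}p^{v_p(F(x^*))}.
\]
Then $m\in\mathcal N$ and $m\ll B^\varkappa$, where $\varkappa=\deg F\in\{2,3\}$.

Let $\mathcal G$ be the set of $x\in\mathcal X$ such that $p^2\nmid m$ for all $p\le B^{4/5}$, and
such that condition (b) of Lemma~\ref{L7} fails. Let $p>p_0$. If $p\mid x$, or if $C_x$ has rank at
most $1$ modulo $p$, then $p^2\mid F(x)$ and $p\mid\nabla F(x)$. Therefore every $x\in\mathcal G$
is primitive, and $C_x$ has rank $2$ modulo each $p\mid m$.

Let $x\in\mathcal G$ and $p^j\,\|\,m$. Diagonalising over $\Z_p$, we see that $C_x$ is soluble over
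$\Q_p$ if and only if $\psi_p(x)^j=1$. At the places not dividing $m$ it is soluble. Define
\[
  r(x)=\sum_{d\mid m}\ \prod_{p\mid d}\psi_p(x)^{v_p(d)}
      =\prod_{p^j\|m}\big(1+\psi_p(x)+\dots+\psi_p(x)^j\big).
\]
Then $0\le r(x)\le\tau(m)$. By the Hasse--Minkowski theorem $C_x$ is soluble if $r(x)>0$. Thus
\begin{equation}\label{lower}
  N(B)\ge\sum_{x\in\mathcal G}w(x/B)\,\frac{r(x)}{\tau(m(x))}.
\end{equation}

To sieve this sum we need to know
\[
  A(q)=\sum_{x\in\mathcal G,\ q\mid m(x)}w(x/B)\,r(x).
\]
We put
\[
  \eta=\delta/300,\qquad L=B^{6\eta},
\]
and evaluate $A(q)$ for the square-free $q\in\mathcal N$ with $q\le B^{2\eta}$.

\paragraph{The reduction of $A(q)$ to the sums $T_0(k)$ and $T_1(k)$.}

For $x\in\mathcal G$, Hilbert's reciprocity law gives $\prod_{p^j\|m}\psi_p(x)^j=1$. So the terms
$d$ and $m/d$ of $r(x)$ are equal. Fix a smooth function $V:(0,\infty)\to[0,1]$ with $V(t)=1$ for
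$t\le1/2$ and $V(t)+V(1/t)=1$. It vanishes for $t\ge2$. Every divisor $d\le2\sqrt m$ of $m$ is
below $B^{8/5}$, and is therefore square-free. Hence
\[
  r(x)=2r^*(x),\qquad\text{where}\quad
  r^*(x)=\sum_{d\in\mathcal N}\mu^2(d)\,\psi_d(x)\,V\big(d/\sqrt{m(x)}\big).
\]
Here we have used that $\psi_d(x)=0$ unless $d\mid m$. The function $r^*$ is defined on the whole
of $\mathcal X$, and there $r^*(x)\ll B^\eps\gcd(x)$.

Let $x\in\mathcal X\setminus\mathcal E$. Every prime $p\le B^{4/5}$ with $p^2\mid m$ is at most
$L$. The product of these primes is also at most $L$, for otherwise it would have a divisor in
$(L,L^2]$. It follows that
\[
  \sum_{\ell\le L,\ \ell^2\mid m}\mu(\ell)=
  \begin{cases}1&\text{if }x\in\mathcal G,\\0&\text{otherwise.}\end{cases}
\]
For $x\in\mathcal X\cap\mathcal E$ the left side is $O(B^\eps)$. Since $s\ge3$, we have
$\sum_{0<|x|\le B}\gcd(x)^2\ll B^{s+\eps}$. So Cauchy's inequality and Lemma~\ref{L7} give
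\begin{equation}\label{AT}
  A(q)=2\sum_{\ell\in\mathcal N,\ \ell\le L}\mu(\ell)\,T([q,\ell^2])+O\big(B^{s+\eps}L^{-1/2}\big),
\end{equation}
where
\[
  T(k)=\sum_{x\in\mathcal X,\ k\mid F(x)}w(x/B)\,r^*(x).
\]

The numbers $k$ that occur are cube-free, lie in $\mathcal N$, and are at most $B^{1/2}$.
Put $K=kW$. In $r^*(x)$ we write $d=d_0f$, where $d_0\mid k$ and $(f,K)=1$. Let
\[
  \phi_{d_0}(h)=K^{-s}\sum_{\substack{x\bmod K\\ k\mid F(x)}}
  \theta(x)\,\psi_{d_0}(x)\,e\Big(\frac{h\cdot x}K\Big),
\]
so that $|\phi_{d_0}(h)|\le k$. For $\xi\in\R^s$ and $t>0$ let
\[
  I(\xi,t)=\int_{\R^s}w(v)\,V\Big(t\sqrt{F_0/|F(v)|}\Big)\,e(-\xi\cdot v)\,dv .
\]
There are constants $0<t_1<t_2$ such that $I(\xi,t)$ does not depend on $t$ for $t\le t_1$, and
vanishes for $t\ge t_2$. Integrating by parts, we see that $I$ and its first partial derivatives
are $O_j((1+|\xi|)^{-j})$ for every $j$, uniformly in $t$.

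We apply Poisson summation modulo $Kf$. The functions $\theta$, $\psi_{d_0}$, $\psi_f$ and the
condition $k\mid F(x)$ are invariant under multiplication of $x$ by units. So the complete sum
factors without any twist of $h$, and
\begin{equation}\label{poisson}
  T(k)=B^s\sum_{d_0\mid k}\mu^2(d_0)\sum_{h\in\Z^s}\phi_{d_0}(h)
  \sum_{(f,K)=1}\frac{\mu^2(f)\beta_f(h)}{f^2}\,
  I\Big(\frac{Bh}{Kf},\frac{d_0f}{B^{\varkappa/2}}\Big).
\end{equation}
We write $T(k)=T_0(k)+T_1(k)$, where $T_0(k)$ is the contribution of $h=0$.

\paragraph{The evaluation of $T_0(k)$.}

Put $\sigma_f=\beta_f(0)f^{-2}$; this is the mean value of $\psi_f$. We claim that for $t>0$
\begin{equation}\label{series}
  \sum_{\substack{f\le t\\(f,K)=1}}\mu^2(f)\,\sigma_f
  =\mathfrak S\prod_{p\mid k}(1+\sigma_p)^{-1}+O\big(K^\eps t^{-1/4}\big),
  \qquad \mathfrak S=\prod_{p>p_0}(1+\sigma_p)>0 .
\end{equation}
In case (I) this is clear, because $0\le\sigma_f\le f^{-2}$ by Lemma~\ref{L4}.

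In case (II) we have $\sigma_p=\chi(p)/p+O(p^{-2})$. Write the function $\mu^2(f)f\sigma_f$,
restricted to $(f,K)=1$, as a Dirichlet convolution $\chi*\gamma$. For $p\nmid K$ we have
$\gamma(p)\ll1/p$, $\gamma(p^2)\ll1$ and $\gamma(p^j)=0$ for $j\ge3$. For $p\mid K$ we have
$\gamma(p)=-\chi(p)$ and $\gamma(p^j)=0$ for $j\ge2$. Hence $\sum_n|\gamma(n)|n^{-3/4}\ll K^\eps$.
Also $\sum_{n\le t}\chi(n)/n=L(1,\chi)+O(t^{-1/4})$ for all $t>0$. So the left side of
\eqref{series} is $L(1,\chi)\sum_n\gamma(n)/n+O(K^\eps t^{-1/4})$. Since
$L(1,\chi)=\prod_p(1-\chi(p)/p)^{-1}>0$, the claim follows.

We have $I(0,d_0f/B^{\varkappa/2})=\int w$ for $f\le t_1B/k$, and $I(0,t)$ has bounded variation.
By \eqref{series} and partial summation, the sum over $f$ in $T_0(k)$ is
\[
  \mathfrak S\prod_{p\mid k}(1+\sigma_p)^{-1}\int w+O\big(kB^{-1/4}\big).
\]
Further, $\sum_{d_0\mid k}\mu^2(d_0)\psi_{d_0}(x)=\prod_{p\mid k}(1+\psi_p(x))$. By the Chinese
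remainder theorem we conclude that
\begin{equation}\label{T0}
  T_0(k)=c_1\alpha(k)B^s+O\big(k^3B^{s-1/4}\big).
\end{equation}
Here $c_1>0$ is the product of $\mathfrak S$, $\int w$ and the mean value of $\theta$, and $\alpha$
is the multiplicative function given by
\[
  \alpha(p^j)=\frac{p^{-js}}{1+\sigma_p}\sum_{\substack{x\bmod p^j\\ p^j\mid F(x)}}
  \big(1+\psi_p(x)\big)\qquad(j=1,2).
\]

Let $n_p$ be the number of zeros of $F$ in $\F_p^s$. Each non-singular zero has $p^{s-1}$ lifts to
a zero modulo $p^2$, and there are $O(p^{s-2})$ singular zeros. Also $\sigma_p\ll1/p$. It follows
that
\begin{equation}\label{alpha}
  0\le\alpha(p^2)\le\alpha(p),\qquad \alpha(p^2)\ll p^{-2},\qquad
  \alpha(p)=\frac{n_p}{p^s}+\sigma_p+O(p^{-2})\ll\frac1p .
\end{equation}
The implied constants here do not depend on $p_0$. So we may suppose that $p_0$ was chosen to make
$\alpha(p)\le1/2$ for all $p>p_0$.

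\paragraph{The estimation of $T_1(k)$.}

We divide the range of $f$ in \eqref{poisson} into $O(\mathcal L)$ intervals $D<f\le2D$ with
$D\ll B^{\varkappa/2}$. For each of them put
\[
  H=KDB^{-1+\delta/100},
\]
so that $H\le D$. By the rapid decay of $I$, the terms with $|h|>H$ contribute $O(1)$.
In particular we need only consider the intervals for which $H\ge1$.

Uniformly in $h$, the function $t\mapsto t^{-2}I\big(Bh/(Kt),d_0t/B^{\varkappa/2}\big)$ is
$O(D^{-2})$ on $[D,2D]$, and its derivative is $O(D^{-3})$. We remove it by partial summation and
then sum over $h$ under the integral sign. The contribution of one interval and one $d_0$ is thus
\[
  \ll kB^sD^{-2}\max_{D\le t\le2D}\ \sum_{0<|h|\le H}
  \Big|\sum_{\substack{D<f\le t\\(f,K)=1}}\mu^2(f)\beta_f(h)\Big| .
\]
The sum over $h$ is of the form \eqref{U}, and we apply Lemma~\ref{L6}. In case (I) we have
$D\ll B^{3/2}$, and so
\[
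  D^{-2}U\ll k^4B^{\delta/25+\eps}\big(D^2B^{-4}+D^{2-\delta}B^{\delta-3}\big)
  \ll k^4B^{\delta/25+\eps}\big(B^{-1}+B^{-\delta/2}\big).
\]
In case (II) we have $D\ll B$, and so
\[
  D^{-2}U\ll k^4B^{\delta/25+\eps}D^3B^{-4}\ll k^4B^{\delta/25-1+\eps}.
\]
Summing over $d_0$ and $D$, we obtain in both cases
\begin{equation}\label{Tone}
  T_1(k)\ll k^5B^{s-\delta/3}.
\end{equation}

\paragraph{The evaluation of $A(q)$.}

We insert \eqref{T0} and \eqref{Tone} into \eqref{AT}. Their error terms contribute
$O(q^5L^{11}B^{s-\delta/3})=O(B^{s-24\eta})$. By \eqref{alpha} we have
$\alpha([q,\ell^2])\le\alpha(\ell^2)\ll\ell^{\eps-2}$ for square-free $\ell$. So extending the main
term to all $\ell\in\mathcal N$ costs $O(B^sL^{-1/2})$. The extended sum is
\[
  \sum_{\ell\in\mathcal N}\mu(\ell)\,\alpha([q,\ell^2])=g(q)\prod_{p>p_0}\big(1-\alpha(p^2)\big),
  \qquad g(q)=\prod_{p\mid q}\frac{\alpha(p)-\alpha(p^2)}{1-\alpha(p^2)} .
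\]
Since $L^{-1/2}=B^{-3\eta}$, there is a constant $c_2>0$ such that
\begin{equation}\label{A}
  A(q)=c_2\,g(q)B^s+O\big(B^{s-5\eta/2}\big)
\end{equation}
for all square-free $q\in\mathcal N$ with $q\le B^{2\eta}$.

By \eqref{alpha} we have $0\le g(p)\le\alpha(p)\le\min(1/2,C/p)$ for some constant $C$, and
\[
  g(p)=n_p\,p^{-s}+\sigma_p+O(p^{-2}).
\]
For each of the $\rho$ irreducible factors of $F$, take the field of definition of one of its
absolutely irreducible components. Let $\iota(p)$ be the total number of prime ideals of norm $p$
in these $\rho$ fields. For large $p$ it is the number of absolutely irreducible components of
$F=0$ that are defined over $\F_p$. The Lang--Weil estimate \cite{LW} therefore gives
$n_p=\iota(p)p^{s-1}+O(p^{s-3/2})$. The series $\sum\sigma_p$ converges. So Mertens' theorem for
number fields yields
\begin{equation}\label{dim}
  \sum_{p_0<p<t}g(p)=\rho\log\log t+O(1)\qquad(t\ge3).
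\end{equation}

\paragraph{The end of the proof.}

Let $u$ be given by Lemma~\ref{L2}, and put
\[
  Z=B^{\eta/u},\qquad P=\prod_{p_0<p<Z}p .
\]
Let $k\mid P$ and $k\le Z$. We apply Lemma~\ref{L2}, with $P/k$ in place of $P$, to the weights
$w(x/B)r(x)$ on the set of $x\in\mathcal G$ with $k\mid m(x)$. Using \eqref{A} we get
\begin{equation}\label{sieved}
  \sum_{\substack{x\in\mathcal G\\(m(x),P)=k}}w(x/B)\,r(x)
  \ \ge\ \frac{c_2}2\,g(k)B^s\prod_{p\mid P}\big(1-g(p)\big)-O\big(B^{s-3\eta/2}\big).
\end{equation}
For the $x$ in this sum, $m/k$ has no prime factor below $Z$, because $p^2\nmid m$ for $p<Z$.
Hence $\Omega(m/k)\ll1$ and $\tau(m)\ll\tau(k)$. Different $k$ give disjoint sets of $x$.
So \eqref{lower}, \eqref{dim} and \eqref{sieved} show that, for some constant $c_3>0$,
\begin{equation}\label{last}
  N(B)\ge c_3B^s\mathcal L^{-\rho}\sum_{k\mid P,\ k\le Z}\frac{g(k)}{\tau(k)}
  -O\big(B^{s-\eta/2}\big).
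\end{equation}

Let $P_1$ be the product of the primes $p_0<p<Z^{c}$, where $c\in(0,1)$ is a constant. Since
$g(p)\le C/p$, we can choose $c$ so small that $\sum_{p\mid P_1}g(p)\log p\le\log Z$. Then
\[
  \sum_{k\mid P_1,\ k>Z}\frac{g(k)}{\tau(k)}
  \le\sum_{k\mid P_1}\frac{g(k)}{\tau(k)}\,\frac{\log k}{\log Z}
  \le\sum_{p\mid P_1}\frac{g(p)\log p}{2\log Z}\sum_{k\mid P_1}\frac{g(k)}{\tau(k)}
  \le\frac12\sum_{k\mid P_1}\frac{g(k)}{\tau(k)} .
\]
Together with \eqref{dim} this gives
\[
  \sum_{k\mid P,\ k\le Z}\frac{g(k)}{\tau(k)}
  \ge\frac12\prod_{p\mid P_1}\Big(1+\frac{g(p)}2\Big)\gg\mathcal L^{\rho/2}.
\]
Substituting into \eqref{last} we obtain $N(B)\gg B^s\mathcal L^{-\rho/2}$, which completes the
proof of Theorem~\ref{T1}. $\square$

\end{document}
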